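\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\Preper}{\mathrm{Preper}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\PGL}{\mathrm{PGL}}
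\newcommand{\id}{\mathrm{id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title[Families of split maps]{Preperiodic points, bifurcations, and small heights in families of split maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the subvarieties of $S\times(\bP^1)^N$ that contain a Zariski-dense set of preperiodic points for an algebraic family of split maps $(f_1,\ldots,f_N)$ over a complex variety $S$. There is no restriction on the dimensions, on the degrees of the maps, or on their type. Over $\Qbar$, the same characterization holds for points of small canonical height. This proves, for split maps, the relative dynamical Manin--Mumford conjecture of DeMarco and Mavraki and its Bogomolov form. We also determine exactly when a wedge product of bifurcation currents of marked points vanishes.

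As applications, we find the optimal fiber power in a recent theorem of DeMarco and Mavraki on families with many special fibers, and we prove the dynamical Andr\'e--Oort conjecture of Baker and DeMarco over parameter spaces of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the preperiodic points of a family of split maps on $(\bP^1)^N$ that lie in a given family $\cX\to S$ of subvarieties. DeMarco and Mavraki \cite[Theorem 1.1]{DM} recently determined when such points are Zariski dense in the fiber power $\cX^{(1+\dim S)}$. Our first main result, Theorem \ref{main1}, answers the question for $\cX$ itself, and hence for each of its fiber powers, and it treats points of small height as well. Its consequences include the optimal exponent in their theorem and the dynamical Andr\'e--Oort conjecture in every dimension; see Theorems \ref{fiber power} and \ref{DAO}.

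The other main results of \cite{DM} describe non-degeneracy and arithmetic bigness, again for high fiber powers. Theorems \ref{main2} and \ref{main3} below give criteria that apply to all subvarieties.

\subsection{Key definitions}
We use the terminology of \cite{DM}. Let $\Phi=(f_1,\ldots,f_N)$ be a split endomorphism of $(\bP^1)^N$ over an algebraically closed field of characteristic $0$, with $d_i=\deg f_i>1$. An irreducible subvariety is {\bf special} if it is preperiodic for a split endomorphism $(g_1,\ldots,g_N)$, where each $g_i$ has degree $>1$ and commutes with an iterate of $f_i$. The preperiodic points of $\Phi$ are Zariski dense in every special subvariety; see \cite[\S1.1]{DM}.

A rational map is {\bf exceptional} if it is a Latt\`es map (elliptic type), or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial or its negative (multiplicative type). These are the maps that come from one-dimensional algebraic groups. A subvariety is {\bf weakly special} if it is special, or if all $f_i$ are exceptional and it is the closure of the image of a coset in the product of their groups.

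Now let $\Phi$ be an algebraic family of split maps over an irreducible complex quasiprojective variety $S$. Throughout, $\cX\subset S\times(\bP^1)^N$ is a closed irreducible subvariety that dominates $S$ and whose geometric generic fiber $X$ is irreducible. The {\bf special dimension} $r_{\Phi,\cX}$ is the least dimension of a special subvariety over $\overline{\C(S)}$ that contains $X$. We write $\hat T_{f_i}$ for the fibered Green current of $f_i$, and $\hat T_\Phi$ for the sum of the pullbacks of these currents to $S\times(\bP^1)^N$. Over $\Qbar$, we set
\[ \hat h_\Phi(s,z_1,\ldots,z_N)=\sum_i\hat h_{f_{i,s}}(z_i). \]

A {\bf pair} $(f,a)$ over an irreducible quasiprojective variety $V$ consists of an algebraic family $f$ of rational maps of degree $>1$ and a morphism $a:V\to\bP^1$. Its {\bf bifurcation current} is $T_{f,a}=(\id,a)^*\hat T_f$. Pairs $(f_1,a_1),\ldots,(f_N,a_N)$ are {\bf related} if the point $(a_1,\ldots,a_N)$ lies in a proper special subvariety of $(\bP^1)^N$ over $\overline{\C(V)}$.

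\subsection{Preperiodic and small points: the first main result}

\begin{theorem}\label{main1}
Let $\Phi$ and $\cX$ be as above. The following are equivalent.
\begin{enumerate}
\item The preperiodic points of $\Phi$ are Zariski dense in $\cX$.
\item $\hat T_\Phi^{\wedge r_{\Phi,\cX}}\wedge[\cX]\neq0$.
\end{enumerate}
If $\Phi$ and $\cX$ are defined over $\Qbar$, these are also equivalent to the following.
\begin{enumerate}
\item[(3)] For every $\epsilon>0$, the set $\{x\in\cX(\Qbar):\hat h_\Phi(x)<\epsilon\}$ is Zariski dense in $\cX$.
\end{enumerate}
In particular, each condition forces $X$ to have codimension at most $\dim S$ in a special subvariety.
\end{theorem}

When the degrees $d_i$ agree, the special subvariety that we construct is preperiodic for a polarized map. So Theorem \ref{main1} proves \cite[Conjecture 1.1]{DM:conj} for polarized split maps, together with the version for small points proposed in \cite[Remark 1.4]{DM:conj} and \cite[Conjecture 1.9]{MS}.

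\begin{remark}
The implication (2)$\Rightarrow$(1) is \cite[Theorem 1.5]{DM:conj} in the polarized case; our contribution is that (1) and (3) imply (2). This was known when $S$ is a point \cite{GNY1,GNY2,MSW}. For $N=1$, see \cite{D}. For Latt\`es maps it follows from the work of K\"uhne \cite{Kuhne} and Gao--Habegger \cite{GH}, and mixtures of exceptional maps are covered by the recent work of Nguyen-Dang on semiabelian schemes \cite{ND}. For non-exceptional maps over a positive-dimensional base, earlier results concern particular subvarieties: two polynomial pairs over a curve \cite{BD1,BD2,FG}, critical points over a curve \cite{JX:DAO}, fiber products with a one-parameter family of curves \cite{MS}, and fiber powers \cite{GY,DM}; see also \cite{JY}. To our knowledge, the case of two arbitrary marked points in a one-parameter family of rational maps was open.
\end{remark}

\subsection{Some consequences of Theorem \ref{main1}}
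We first return to fiber powers. Assume, as in \cite[Theorem 1.1]{DM}, that $\cX$ is flat over $S$ and that $X$ dominates each factor $\bP^1$. Call $J\subset\{1,\ldots,N\}$ {\bf free} if there is no nonempty $J'\subset J$ for which the projection of $X$ to $(\bP^1)^{J'}$ lies in a proper weakly special subvariety. Define the {\bf defect} of $X$ by
\[ c=\max\{|J|: J\text{ is free}\}-\dim X\ \geq0. \]
For example, if at most one $f_i$ is exceptional and $X$ lies in no proper special subvariety, then $c$ is the codimension of $X$. Put
\[ m_0=1\ \text{ if }c=0,\qquad m_0=1+\left\lfloor\frac{\dim S}{c}\right\rfloor\ \text{ if }c>0. \]

\begin{theorem}\label{fiber power}
Under these assumptions, the following are equivalent for every $m\geq m_0$.
\begin{enumerate}
\item The fiber $X_s$ is special for a Zariski-dense set of $s\in S(\C)$.
\item The preperiodic points of $\Phi^{(m)}$ are Zariski dense in the fiber power $\cX^{(m)}$.
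\end{enumerate}
They can hold only if $c=0$. Over $\Qbar$, one may use points of arbitrarily small height in (2).
\end{theorem}

The equivalence for $m=1+\dim S$ is part of \cite[Theorem 1.1]{DM}. The value $m_0$ is optimal for all values of $c$ and $\dim S$; see Remark \ref{sharp}.

Applied to the graph of a tuple of marked points, Theorem \ref{main1} gives the implication from density to relations predicted in \cite[Conjecture 6.1]{D}.

\begin{corollary}\label{marked points}
If $N>\dim V$ pairs over $V$ are simultaneously preperiodic at a Zariski-dense set of parameters, then they are related.
\end{corollary}

For critical points, we obtain the dynamical Andr\'e--Oort conjecture \cite[Conjecture 1.10]{BD2} and its Bogomolov form.

\begin{theorem}\label{DAO}
Let $f$ be an algebraic family of rational maps of degree $d>1$ over an irreducible variety $V$ of dimension $n$, with marked critical points $c_1,\ldots,c_{2d-2}$. Assume that $V$ maps generically finitely to its image in the moduli space $\mathrm M_d$. The following are equivalent.
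\begin{enumerate}
\item The postcritically finite parameters are Zariski dense in $V$.
\item Any $n+1$ of the $c_i$ define a point of a proper $(f,\ldots,f)$-preperiodic subvariety of $(\bP^1)^{n+1}$ over $\overline{\C(V)}$.
\end{enumerate}
Over $\Qbar$, they are also equivalent to the density of $\{t:\sum_i\hat h_{f_t}(c_i(t))<\epsilon\}$ for every $\epsilon>0$. When they hold, there is a set $B$ of at most $n$ indices such that, for each $j\notin B$, either $c_j$ is persistently preperiodic, or for some $i\in B$ the point $(c_i,c_j)$ lies on an $(f,f)$-preperiodic curve that dominates both factors.
\end{theorem}

\begin{remark}
For $n=1$, this is the theorem of Ji and Xie \cite{JX:DAO}, which followed the polynomial case of Favre and Gauthier \cite{FG}. We do not use these results, but we do rely on the local rigidity theorem of Ji and Xie \cite{JX:local}.
\end{remark}

\subsection{Bifurcations and non-degeneracy: the second main result}
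For pairs $(f_i,a_i)$ over $V$ and a set $J$ of indices, let
\[ \rho_J:V\rightarrow\prod_{i\in J}(\Rat_{d_i}\times\bP^1)/\PGL_2 \]
be the moduli map.

\begin{theorem}\label{main2}
Let $(f_1,a_1),\ldots,(f_N,a_N)$ be pairs over an irreducible complex quasiprojective variety $V$. Then
\[ T_{f_1,a_1}\wedge\cdots\wedge T_{f_N,a_N}\neq0 \]
if and only if the pairs are not related and $\dim\rho_J(V)\geq|J|$ for every $J\subset\{1,\ldots,N\}$.
\end{theorem}

Recall that $\cX$ is {\bf non-degenerate} if $\hat T_\Phi^{\wedge\dim\cX}\wedge[\cX]\neq0$. The coordinates define $N$ pairs over $V=\cX$, and $\cX$ is non-degenerate exactly when some $\dim\cX$ of them satisfy the conditions of Theorem \ref{main2}.

\begin{remark}
Non-degeneracy of the particular fiber power $\cX^{(\dim S)}$ is characterized in \cite[Theorems 1.13 and 1.14]{DM}. For Latt\`es maps, Theorem \ref{main2} corresponds to Gao's theorem on the rank of the Betti map \cite{Gao}.
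\end{remark}

\subsection{Arithmetic bigness: the third main result}
Over $\Qbar$, the height $\hat h_\Phi$ comes from a nef adelic line bundle $\Lbar_\Phi$ in the sense of Yuan and Zhang \cite{YZ}.

\begin{theorem}\label{main3}
Let $\Phi$ and $\cX$ be defined over $\Qbar$. Then $\Lbar_\Phi|_{\cX}$ has positive arithmetic volume if and only if $\cX$ is non-degenerate and $r_{\Phi,\cX}>\dim\cX$.
\end{theorem}

\begin{remark}
The bigness criterion \cite[Theorem 1.15]{DM} for $\cX^{(1+\dim S)}$ assumes that elliptic and multiplicative factors do not occur together. That assumption enters only through \cite[Proposition 10.5]{DM}, whose mixed version is the case of (3)$\Rightarrow$(1) in Theorem \ref{main1} where all maps are exceptional. So the assumption can be dropped. This particular case also follows from \cite{ND}.
\end{remark}

\subsection{Proof ideas}
There are two new ingredients. The first, Proposition \ref{restriction}, says that the vanishing of a geometric or arithmetic intersection number passes to any hypersurface along which one of the marked points becomes preperiodic. The Vandermonde determinant of $M$ points of the orbit vanishes to order $\gg M^2$ along the hypersurface, while it can be bounded in terms of the canonical metric with an error of only $O(M\log M)$. The upper bound is Baker's \cite{Baker1}, and he played the two growth rates against each other in \cite{Baker2}. Here the geometric statement allows us to handle degenerate subvarieties. The arithmetic statement converts small points into preperiodic points on many curves. On each of these curves, equidistribution makes two bifurcation measures proportional, as in \cite{BD1}.

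The second ingredient, Proposition \ref{local}, extracts an exact orbit relation from proportional bifurcation measures on a disk. Following Ji and Xie \cite{JX:DAO}, we rescale at a transcendental parameter to produce local symmetries between measures of maximal entropy. They work at parameters that are typical for the bifurcation measure, and they use critical marked points to obtain non-uniform hyperbolicity. We choose instead a parameter where one marked point lies in a hyperbolic Cantor set. The rescalings of the other marked point are then automatically normal, by Zalcman's lemma. Levin's theorem \cite{Levin} leaves only finitely many limits, a use of his theorem that goes back to \cite{LP}. Finally, expansion forces the orbit to lie exactly on the graph of a limit.

We use neither the main theorems of \cite{DM} nor the non-archimedean rigidity theorem of \cite{JY}.

\bigskip
\section{Marked points, currents, and heights}

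In this section, we set up notation, state the known results that we need, and prove the easy implications of Theorems \ref{main1} and \ref{main2}.

\subsection{Active sets and circuits}
Let $V$ be irreducible of dimension $n$, with finitely many pairs $(f_i,a_i)$ over $V$. Put $T_i=T_{f_i,a_i}$ and $\xi_{i,m}(t)=f_{i,t}^m(a_i(t))$. The current $\hat T_{f_i}$ has continuous local potentials, and its slice at $t$ is the measure of maximal entropy $\mu_{f_{i,t}}$. We have
\begin{equation}\label{invariance}
(\id,\xi_{i,m})^*\hat T_{f_i}=d_i^m\,T_i\qquad\text{and}\qquad T_i\wedge T_i=0.
\end{equation}
For a set $J$ of indices, put $a_J=(a_i)_{i\in J}$ and $T_J=\bigwedge_{i\in J}T_i$, with $T_\emptyset=1$. We call $J$ {\bf active} if $T_J\neq0$. Subsets of active sets are active. A {\bf circuit} is a minimal set that is not active.

Currents on an irreducible subvariety $Z$ are always taken on its smooth locus. We say that $a_i$ is {\bf preperiodic on $Z$} if $\xi_{i,m}=\xi_{i,m'}$ identically on $Z$ for some $m\neq m'$. In that case $T_i=0$ on $Z$, by \eqref{invariance}. Conversely, we have DeMarco's theorem.

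\begin{theorem}[{\cite[Theorem 1.1]{D}}]\label{stable}
If $T_i=0$ on $Z$, then either $a_i$ is preperiodic on $Z$ or the pair $(f_i,a_i)$ is isotrivial on $Z$.
\end{theorem}

Let $\Preper(J)\subset V(\C)$ be the set of parameters at which every $a_i$, $i\in J$, is preperiodic. Over $\Qbar$, we say that $J$ {\bf has small points} if the set where $\sum_{i\in J}\hat h_{f_{i,t}}(a_i(t))<\epsilon$ is Zariski dense for every $\epsilon>0$. This holds if $\Preper(J)$ is Zariski dense, because $\Preper(J)$ is then a union of subvarieties defined over $\Qbar$.

The currents $T_J$ put no mass on proper analytic subsets. So activity is unchanged by a dominant base change $V'\to V$. The same is true of relatedness, of the density of $\Preper(J)$, and of the existence of small points. We will shrink $V$ and pass to finite covers freely, and we assume that $V$ is smooth and closed in an affine space.

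\subsection{Elementary relations}\label{elementary}
Here we work over the algebraic closure of the function field of $V$. If $f_i$ is exceptional, there is a group $G_i$, either $\Gm$ or an elliptic curve, with a quotient map $G_i\to\bP^1$ by a finite group of group automorphisms, such that an iterate of $f_i$ is induced by an endomorphism of $G_i$. (In the description of Latt\`es maps in \cite{Milnor}, take as origin a periodic point among the fixed points of the deck group.) The quotient map omits at most two points, and these are periodic. If $a_i$ is not one of them, let $P_i\in G_i$ be a lift of $a_i$.

A set $I$ of indices satisfies an {\bf elementary relation} if one of the following holds.
\begin{enumerate}
\item[(R1)] Some $a_i$ with $i\in I$ is preperiodic.
\item[(R2)] For distinct $i,j\in I$ with $f_i$ and $f_j$ non-exceptional, $(a_i,a_j)$ lies on an irreducible curve that dominates both factors and is preperiodic for $(f_i^\alpha,f_j^\beta)$, for some $\alpha,\beta\geq1$.
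\item[(R3)] For a nonempty set $I'\subset I$ of exceptional indices, there are isogenies $\chi_i:G_i\to G$ to a common group with $\sum_{i\in I'}\chi_i(P_i)=0$.
\end{enumerate}
If (R2) holds for $(\xi_{i,m},\xi_{j,k})$ with a curve $C$, then it holds for $(a_i,a_j)$ with a component of $(f_i^m,f_j^k)^{-1}(C)$. Indeed, the forward images of this component are among the components of the preimages of the finitely many forward images of $C$.

One split map $\Psi=(g_i)$ accounts for all of these relations. Choose $n_i\geq1$ with $d_i^{n_i}=d_j^{n_j}$ whenever $d_i$ and $d_j$ are multiplicatively dependent, and let $q$ be one of the numbers $d_i^{n_i}$. Put $g_i=f_i^{2n_i}$ if $f_i$ is non-exceptional. Otherwise let $g_i$ be induced by $[q]$ on an elliptic curve or by $[q^2]$ on $\Gm$. Each $g_i$ commutes with an iterate of $f_i$, and $\Psi$ is polarized if the $d_i$ are equal.

\begin{lemma}\label{Psi}
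If $I$ satisfies an elementary relation, then $a_I$ lies on a $\Psi_I$-preperiodic hypersurface of $(\bP^1)^I$.
\end{lemma}

\begin{proof}
For (R1), commuting maps have the same preperiodic points. For (R2), comparing degrees on a periodic curve gives $d_i^\alpha=d_j^\beta$ \cite[Proposition 2.1]{DM}, so $(f_i^\alpha,f_j^\beta)$ and $(g_i,g_j)$ share an iterate. For (R3), the kernel of $\sum\chi_i$ is mapped into itself by multiplication by any integer, so its components are preperiodic.
\end{proof}

\subsection{Adelic line bundles}\label{adelic}
By \cite[Theorem 6.1.1]{YZ}, the nef model bundles $d_i^{-m}\xi_{i,m}^*\mathcal O(1)$ converge to a geometric adelic line bundle $\widetilde L_i$ on $V$. Over $\Qbar$, with the standard metrics on $\mathcal O(1)$, they converge to a nef adelic line bundle $\Lbar_i$ whose height is $\hat h_{f_{i,t}}(a_i(t))$. Intersection numbers of these bundles are limits of the corresponding numbers on projective models. They are nonnegative, and they satisfy the projection formula for generically finite maps \cite[Propositions 4.1.1 and 4.1.2]{YZ}. We write $\widetilde L_J$ and $\Lbar_J$ for the intersection products over $i\in J$.

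Let $H$ be the hyperplane class of the ambient space and $\omega_{\rm FS}$ its Fubini--Study form. For an irreducible closed subvariety $Z$ of dimension $p\geq|J|$, we have
\begin{equation}\label{mass}
(\widetilde L_J\cdot H^{p-|J|})_Z=\int_Z T_J\wedge\omega_{\rm FS}^{p-|J|};
\end{equation}
see \cite[Lemma 5.4.4]{YZ} and \cite[Theorem 1.2]{Guo}. This number vanishes exactly when $T_J=0$ on $Z$.

\begin{theorem}[Yuan--Zhang]\label{YZ}
Put $T=\sum_{i\in J}T_i$, and assume that $T^{\wedge n}\neq0$.
\begin{enumerate}
\item The union of the irreducible curves on which $T=0$ is not Zariski dense in $V$.
\item Over $\Qbar$, the set $J$ has small points if and only if $(\sum_{i\in J}\Lbar_i)^{n+1}=0$.
\item Over a number field, if $n=1$, the Galois orbits of any sequence of distinct algebraic points of $\Preper(J)$ equidistribute to $T/\int T$.
\end{enumerate}
\end{theorem}

\begin{proof}
The nef bundle $\widetilde L=\sum_{i\in J}\widetilde L_i$ is big by \eqref{mass}. By Siu's inequality \cite[Theorem 5.2.2]{YZ}, a multiple of $k\widetilde L-H$ has a nonzero effective section for large $k$. On a curve not contained in the zero locus of this section, $k\deg\widetilde L\geq\deg H>0$. This gives (1). Part (2) is the fundamental inequality \cite[Theorem 5.3.3]{YZ}, and (3) is the equidistribution theorem \cite[Theorem 5.4.3]{YZ}.
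\end{proof}

\subsection{Auxiliary pairs}
Fix a Latt\`es map $\Lambda$ over $\Q$. A regular function $b$ on $V$ defines an {\bf auxiliary pair} $(\Lambda,b)$, with current $b^*\mu_\Lambda$. The measure $\mu_\Lambda$ dominates a positive multiple of the spherical area form. So algebraically independent functions form an active set. Moreover, the sum of the currents of the affine coordinates locally dominates a K\"ahler form. Expanding its powers, we see that any active set $J$ can be {\bf completed} to an active set of size $n$ by adding $n-|J|$ coordinate functions.

\begin{lemma}\label{dimension bound}
Let $J$ be active, and let $b:V\to\bA^{n-|J|}$ complete it. There is a dense Zariski-open set $V^\circ$ with the following property. If an irreducible subvariety $Z$ meets $V^\circ$ and $T_i=0$ on $Z$ for all $i\in J$, then $b|_Z$ is generically finite onto its image. In particular, $\codim Z\geq|J|$.
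\end{lemma}

\begin{proof}
Apply Theorem \ref{YZ}(1) to the completed set, and let $V^\circ$ avoid the resulting curves. If $b|_Z$ were not generically finite, a general point of $Z$ would lie on a curve in a fiber of $b|_Z$. All the currents of the completed set would vanish on this curve.
\end{proof}

\subsection{Prerepelling parameters}\label{prerepelling}
A parameter $t_0$ is {\bf transversally prerepelling} for $J$ if there are $m\geq0$ and holomorphic germs $p_i(t)$ of repelling periodic points of $f_{i,t}$ such that the functions $\xi_{i,m}-p_i$, $i\in J$, written in local coordinates, vanish at $t_0$ and have independent differentials there.

\begin{theorem}\label{density}
If $J$ is active, its transversally prerepelling parameters are Zariski dense in $V$.
\end{theorem}

This is due to Dujardin \cite[Theorem 0.1]{Dujardin} for critical points. In the form stated, it follows by completing $J$ and applying \cite[Proposition 2.5]{DM} to the graph of the $n$ marked points.

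A {\bf flag} for $J=\{j_1,\ldots,j_k\}$ is a chain $V=Z_0\supset Z_1\supset\cdots\supset Z_k$ of irreducible closed subvarieties, with $\codim Z_l=l$, such that $a_{j_l}$ is preperiodic on $Z_l$ but not on $Z_{l-1}$. A transversally prerepelling parameter lies on the last member of a flag, for any ordering of $J$. Namely, let $Z_l$ be the Zariski closure of the germ cut out by the first $l$ equations $\xi_{j,m}=p_j$. These equations are locally equivalent to algebraic preperiodicity conditions, so $Z_l$ has codimension $l$, and it is defined over $\Qbar$ if the pairs are. If $a_j$, with $j=j_l$, were preperiodic on $Z_{l-1}$, then $\xi_{j,m}=p_j$ would hold on $Z_{l-1}$ near $t_0$, since a repelling cycle is simple and contains no critical point. This contradicts transversality.

The next lemma is a standard similarity between parameter space and phase space; compare \cite{Tan,BE}.

\begin{lemma}\label{charts}
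Let $J$ be active. There are $t_0\in V(\C)$, disks $U_i\subset\C$ meeting the Julia sets of $f_{i,t_0}$, integers $m_k$, and holomorphic maps $\theta_k:\prod_{i\in J}U_i\to V(\C)$ converging uniformly to $t_0$, such that
\[ \xi_{i,m_k}(\theta_k(z))=z_i\qquad\text{for all }i\in J. \]
\end{lemma}

\begin{proof}
Let $t_0$ be transversally prerepelling, and let $p$ be a common period of the $p_i$. Choose holomorphic linearizations $\Pi_i$, with $\Pi_i(t,0)=p_i(t)$, $\partial_u\Pi_i(t,0)\neq0$, and
\[ f_{i,t}^p(\Pi_i(t,u))=\Pi_i(t,\lambda_i(t)u). \]
Write $\xi_{i,m}(t)=\Pi_i(t,x_i(t))$ with $x_i(t_0)=0$. The $x_i$ are coordinates on some $|J|$-dimensional submanifold through $t_0$. Let $t_k(u)$ be its point with $x_i=\lambda_i(t_0)^{-k}u_i$. Then $t_k(u)\to t_0$ exponentially fast, so $(\lambda_i(t_k(u))/\lambda_i(t_0))^k\to1$. Hence
\[ \xi_{i,m+kp}(t_k(u))\rightarrow\Pi_i(t_0,u_i) \]
locally uniformly. The limit map is invertible near $u=0$. So for large $k$ these maps have inverses on a fixed polydisk about $(p_i(t_0))$. Compose the inverses with $t_k$, and pass to smaller disks to avoid $\infty$.
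\end{proof}

\begin{proposition}\label{easy}
Let $J$ be an active subset of $\{1,\ldots,N\}$.
\begin{enumerate}
\item The pairs indexed by $J$ are not related.
\item If $(a_1,\ldots,a_N)$ lies in a special subvariety of dimension $|J|$, then $\Preper(\{1,\ldots,N\})$ is Zariski dense.
\end{enumerate}
\end{proposition}

\begin{proof}
Commuting families have the same Green current and the same preperiodic points. So in each part we may assume that the special subvariety in question is preperiodic for the maps $f_i$ themselves.

Let $W\subset V\times(\bP^1)^J$ be a proper Zariski-closed set with $\Phi_J(W)\subset W$. We claim that, for a Zariski-dense set of $t$, the orbit of $a_J(t)$ is finite and avoids $W_t$. Since $V$ may be shrunk, it suffices to find one such $t$, and we may assume that all fibers $W_t$ are proper subsets. Apply Lemma \ref{charts}, and choose $q\in\prod U_i$ outside $W_{t_0}$ whose coordinates are repelling periodic points. Let $q(t)$ be its continuation. For large $k$, the map $z\mapsto q(\theta_k(z))$ has a fixed point $z$ near $q$. At $t=\theta_k(z)$, the orbit of $a_J(t)$ lands on the periodic point $q(t)\notin W_t$. By forward invariance, the whole orbit avoids $W_t$. This proves the claim.

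If $a_J$ lay in a proper preperiodic subvariety, the union $W$ of its forward images would contradict the claim. This proves (1).

For (2), let $W'\subset V\times(\bP^1)^N$ be the union of the forward images of the given subvariety. Let $W\subset V\times(\bP^1)^J$ be the set over which $W'$ has infinite fibers. Then $W$ is closed and forward invariant, and it is a proper subset because $\dim W'=n+|J|$. At each parameter given by the claim, the orbit of $(a_1(t),\ldots,a_N(t))$ lies in finitely many finite fibers.
\end{proof}

\bigskip
\section{Restriction to preperiodic hypersurfaces}

In this section, we show that the vanishing of an intersection number persists on a hypersurface where a marked point becomes preperiodic. No assumption is made on the multiplier of the cycle or on transversality.

\subsection{The restriction principle}

\begin{proposition}\label{restriction}
Let $Z\subset Y\subset V$ be irreducible closed subvarieties, of dimensions $p-1$ and $p$. Let $(f,a)$ be a pair such that $a$ is preperiodic on $Z$ but not on $Y$, and let $J$ be a set of indices.
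\begin{enumerate}
\item If $T_{f,a}\wedge T_J=0$ on $Y$, then $T_J=0$ on $Z$.
\item Suppose that all data are defined over $\Qbar$ and that $|J|=p$. Let $\Lbar$ be the adelic line bundle of $(f,a)$. If $(\Lbar\cdot\Lbar_J)_Y=0$, then $(\Lbar_J)_Z=0$.
\end{enumerate}
\end{proposition}

For $J=\emptyset$, part (1) says that $T_{f,a}\neq0$ on $Y$.

\begin{proof}
Replace $Y$ by its normalization and $Z$ by a divisor above it, and shrink around the generic point of $Z$. This affects neither the hypotheses nor the conclusions. We may then assume that $Y$ is smooth and closed in $\bA^e$, that $f$ has a homogeneous lift $F$ of degree $d$ over $\mathcal O(Y)$ whose resultant is a unit, and that $a$ has a lift $A:Y\to\bA^2\setminus\{0\}$. Put $A_k=F^k(A)$ and $\xi_k=f^k(a)$.

In case (1), let $v$ be the usual absolute value of $\C$. In case (2), let $v$ run over the places of a number field of definition. Put
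\[ \psi_v(t)=\log\max\{1,\|t\|_v\}+c_v, \]
where $c_v=1$ on a sufficiently large finite set of places including the archimedean ones, and $c_v=0$ elsewhere. The coefficients of $F$ and the inverse of its resultant are regular functions. Hence $\big|\log\|F_t(z)\|_v-d\log\|z\|_v\big|\leq C\psi_v(t)$ for a constant $C$. The escape rate $\cG_v=\lim d^{-k}\log\|F^k\|_v$ therefore satisfies
\begin{equation}\label{escape}
\cG_v\circ F=d\,\cG_v,\qquad \big|\cG_v(t,z)-\log\|z\|_v\big|\leq C\psi_v(t).
\end{equation}

\smallskip
{\em A determinant.} We construct a basis of binary forms as in \cite{Baker1}. The two coordinates of $F^k$ are coprime forms of degree $d^k$ over the function field of $Y$. So every form of degree $D\geq2d^k-1$ is a combination of them with coefficients of degree $D-d^k$. Apply this repeatedly, each time with the largest admissible $k\geq0$. Each value of $k$ is used at most $2d$ times. It follows that, for $M\geq2$, the forms of degree $M-1$ have a basis $B_0,\ldots,B_{M-1}$ in which each $B_j$ is a product of $O(\log M)$ coordinates of iterates of $F$. By \eqref{escape}, a coordinate of $F^k(z)$ has logarithmic size at most $d^k\cG_v(z)+C\psi_v$. Thus
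\[ \log|B_j(z)|_v\leq(M-1)\,\cG_v(z)+O(\log M)\,\psi_v, \]
with an implied constant independent of $M$ and $v$. Set
\[ \Delta_M=\det\big(B_j(A_k)\big)_{0\leq j,k<M}=\delta_M\prod_{0\leq k<l<M}\det(A_k,A_l), \]
where $\delta_M\in\mathcal O(Y)\setminus\{0\}$ is, up to sign, the determinant of the coefficients of the $B_j$. Since $a$ is not preperiodic on $Y$, we have $\Delta_M\neq0$.

On $Z$, the orbit of $a$ has some finite number $q$ of elements. So at least $M^2/(2q)-M/2$ of the factors $\det(A_k,A_l)$ vanish along $Z$, and
\begin{equation}\label{order}
\ord_Z\Delta_M\geq\frac{M^2}{2q}-\frac M2.
\end{equation}
On the other hand, put $N_M=(M-1)(1+d+\cdots+d^{M-1})$. Expanding the determinant, and using $\log M!\leq M\log M$ at the archimedean places, we get
\[ \log|\Delta_M|_v\leq N_M\,\cG_v(A)+O(M\log M)\,\psi_v. \]
Also $d^m\cG_v(A)\leq\log\|A_m\|_v+C\psi_v$. So there is an integer $C_M=O(M\log M)$ such that, whenever $d^m\geq N_M$,
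\begin{equation}\label{small section}
d^m\log|\Delta_M|_v\leq N_M\log\|A_m\|_v+d^mC_M\,\psi_v\qquad\text{for all }v.
\end{equation}

\smallskip
{\em Intersection numbers.} Let $Y_m$ be the normalization of the closure of the graph of $(\xi_m,(\xi_{j,m})_{j\in J})$ in $\bP^e\times(\bP^1)^{1+|J|}$. Over $Y$, the bundle $\xi_m^*\mathcal O(1)$ has a trivializing section of norm $\|A_m\|_v^{-1}$. Give $H$ the nef metric for which the equation of the hyperplane at infinity has norm $\exp(-\psi_v)$. Then \eqref{small section} says that $\Delta_M^{d^m}$ defines a rational section $s$ of
\[ N_M\,\xi_m^*\mathcal O(1)+d^mC_M\,H \]
of norm at most $1$ at every $v$. Since $Y_m$ is normal and $s$ is bounded, $s$ is regular on $Y_m$. Its divisor contains the closure of $Z$ with multiplicity $d^m\ord_Z\Delta_M$.

In case (1), we may assume $|J|\leq p-1$. Intersect this divisor with the nef classes $d_j^{-m}\xi_{j,m}^*\mathcal O(1)$, $j\in J$, and with $H^{p-1-|J|}$. Divide by $d^m$ and let $m\to\infty$. With $\Theta=\widetilde L_J\cdot H^{p-1-|J|}$, and with $L$ the geometric bundle of $(f,a)$, we obtain
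\begin{equation}\label{key inequality}
\ord_Z(\Delta_M)\,(\Theta)_Z\leq N_M\,(L\cdot\Theta)_Y+C_M\,(H\cdot\Theta)_Y.
\end{equation}
In case (2), use $s$ in the induction formula for arithmetic intersection numbers. The other components of its divisor have nonnegative height, and the integrals of $-\log\|s\|_v$ are nonnegative. So \eqref{key inequality} holds again, with $\Theta=\Lbar_J$, $L=\Lbar$, and $H$ metrized as above.

In both cases $(L\cdot\Theta)_Y=0$ by hypothesis. Divide by $M^2$ and let $M\to\infty$. By \eqref{order}, we find $(\Theta)_Z=0$. Together with \eqref{mass}, this proves both statements.
\end{proof}

\subsection{Consequences for flags and active sets}

\begin{corollary}\label{flags}
Let $Z$ be the last member of a flag for $J$, and let $j\notin J$.
\begin{enumerate}
\item The set $J$ is active.
\item If $J\cup\{j\}$ is not active, then $T_j=0$ on $Z$.
\item Over $\Qbar$, if $|J|=n$ and $\Lbar_j\cdot\Lbar_J=0$, then $a_j$ is preperiodic at the point $Z$.
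\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{restriction} successively along the flag. In (1), the vanishing of $T_J$ would give $T_\emptyset=0$ on $Z$. In (3), the final intersection number is the canonical height of $a_j$ at $Z$.
\end{proof}

\begin{corollary}\label{excess}
If $I$ is not active, then every $t\in\Preper(I)$ lies in an irreducible subvariety of codimension at most $|I|-1$ on which all $a_i$, $i\in I$, are preperiodic.
\end{corollary}

\begin{proof}
For each $i\in I$, choose an equation $\xi_{i,m}=\xi_{i,m'}$ with $m\neq m'$ that holds at $t$. Impose these equations one at a time, always passing to an irreducible component through $t$, and skipping any $a_i$ that is already preperiodic on the current subvariety. If no index were skipped, we would obtain a flag for $I$, contrary to Corollary \ref{flags}(1).
\end{proof}

\begin{corollary}\label{matroid}
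In any finite set $E$ of pairs, all maximal active subsets have the same cardinality.
\end{corollary}

\begin{proof}
Let $J\subset E$ be a maximal active subset. By Theorem \ref{density}, the last members $Z$ of the flags for $J$ have Zariski-dense union. They have codimension $|J|$. By Corollary \ref{flags}(2), we have $T_i=0$ on each $Z$ for all $i\in E$. Lemma \ref{dimension bound} now gives $|J'|\leq|J|$ for every active $J'\subset E$.
\end{proof}

\bigskip
\section{Proportional bifurcation measures on a disk}

In this section, we show that proportional bifurcation measures force an orbit relation at every parameter in a Cantor set. The argument is local and uses no arithmetic.

\subsection{Symmetries of maximal-entropy measures}

\begin{theorem}\label{rigidity}
Let $f$ and $g$ be complex rational maps of degrees $>1$, with $f$ non-exceptional. Let $D$ be a round disk meeting the Julia set of $f$.
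\begin{enumerate}
\item Suppose that injective holomorphic maps $\sigma_k:D\to\bP^1$ converge to the identity, and that each $\sigma_k^*\mu_f$ is a positive multiple of $\mu_f|_D$. Then $\sigma_k=\id$ for large $k$.
\item Suppose that $\sigma:D\to\bP^1$ is injective and holomorphic, and that $\sigma^*\mu_g$ is a positive multiple of $\mu_f|_D$. Then $g$ is non-exceptional, and the graph of $\sigma$ lies in an irreducible algebraic curve that is preperiodic for $(f^\alpha,g^\beta)$, for some $\alpha,\beta\geq1$.
\end{enumerate}
\end{theorem}

Part (1) is Levin's theorem \cite[Theorem 1]{Levin}, as formulated in \cite{JX:local}. The algebraicity in (2) is the theorem of Ji and Xie \cite[Theorem 1.7]{JX:local}, which extends work of Dujardin, Favre, and Gauthier \cite{DFG}. If $g$ were exceptional, small translations in its group would preserve $\mu_g$ near a general point of its Julia set, and conjugating them by $\sigma$ would contradict (1).

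\begin{lemma}\label{normality}
Let $g$ be a holomorphic family of rational maps over a disk $U$. Let $\phi_m:U\to U$ and $\sigma_m:U\to\bP^1$ be holomorphic, with $\phi_m$ converging uniformly to a constant $t\in U$. Suppose that $(\phi_m,\sigma_m)^*\hat T_g$ converges weakly to a measure $\nu$ without atoms. Then $\{\sigma_m\}$ is a normal family, and every limit $\sigma$ satisfies $\sigma^*\mu_{g_t}=\nu$.
\end{lemma}

\begin{proof}
Since $\hat T_g$ has continuous potentials, its pullback is continuous under locally uniform convergence of holomorphic maps. This gives the last assertion.

Suppose that the family is not normal. By Zalcman's lemma \cite{Zalcman}, along a subsequence there are $w_m\to w\in U$ and $r_m\to0$ such that $\sigma_m(w_m+r_m\zeta)$ converges to a nonconstant map $\chi:\C\to\bP^1$. Its image omits at most two points, so $\chi^*\mu_{g_t}\neq0$. Hence there are $R,\delta>0$ such that $(\phi_m,\sigma_m)^*\hat T_g$ gives mass at least $\delta$ to $D(w_m,Rr_m)$ along the subsequence. So $\nu$ has an atom at $w$, a contradiction.
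\end{proof}

\subsection{Horseshoes}\label{horseshoes}
Let $f$ be a holomorphic family over a polydisk $\bU$, equipped with the maximum norm, and let $U\subset\C$ be a round disk. A {\bf horseshoe} for $f$ on $U$ will mean two holomorphic maps $\gamma_0,\gamma_1:\bU\times U\to U$, with images in disjoint compact subsets of $U$, such that
\[ f_s(\gamma_\epsilon(s,w))=w,\qquad |\gamma_\epsilon(s,w)-\gamma_\epsilon(s',w')|\leq\tfrac14\|s-s'\|+\tfrac14|w-w'|. \]
Let $\Sigma=\{0,1\}^{\mathbb N}$, with shift $\tau$. For $\omega\in\Sigma$, put
\[ \Gamma_{\omega,m}(s,\cdot)=\gamma_{\omega_0}(s,\cdot)\circ\cdots\circ\gamma_{\omega_{m-1}}(s,\cdot). \]
By induction,
\begin{equation}\label{Lipschitz}
|\Gamma_{\omega,m}(s,w)-\Gamma_{\omega,m}(s',w')|\leq\tfrac13\|s-s'\|+4^{-m}|w-w'|.
\end{equation}
So $\Gamma_{\omega,m}(s,w)$ converges to a holomorphic function $h_\omega(s)$, which is $\frac13$-Lipschitz and depends continuously on $\omega$ in the uniform norm. We have $f_s(h_\omega(s))=h_{\tau\omega}(s)$. For each $s$, the map $\omega\mapsto h_\omega(s)$ is injective. Its values lie in the Julia set, because $|f_s'|\geq4$ at all of them. If $\omega$ is periodic, $h_\omega(s)$ is a repelling periodic point.

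Now suppose that $\bU=U$, and consider the marked point $a(s)=s$. Fix $\omega$, and let $t\in U$ be the unique fixed point of $h_\omega$. Put
\[ z_m=f_t^m(a(t))=h_{\tau^m\omega}(t). \]
For $m\geq1$ and $w\in U$, let $\phi_m(w)$ be the unique fixed point of $s\mapsto\Gamma_{\omega,m}(s,w)$. Then $\phi_m:U\to U$ is holomorphic and $\phi_m(z_m)=t$. By \eqref{Lipschitz}, it is $\frac32 4^{-m}$-Lipschitz, so $\phi_m\to t$ uniformly. From the definition,
\begin{equation}\label{recursion}
\phi_{m+1}(w)=\phi_m\big(\gamma_{\omega_m}(\phi_{m+1}(w),w)\big).
\end{equation}
Also $f_s^m(a(s))=w$ for $s=\phi_m(w)$. With $d=\deg f$, invariance of the Green current gives
\begin{equation}\label{similarity}
d^m\phi_m^*T_{f,a}=(\phi_m,\id)^*\hat T_f\longrightarrow\mu_{f_t}|_U\neq0.
\end{equation}
In particular, $T_{f,a}\neq0$ on $U$.

\subsection{From symmetries to orbit relations}
Fix a nonempty closed set $\Omega\subset\Sigma$ with $\tau(\Omega)\subset\Omega$ that has no isolated points and no periodic points. A Sturmian subshift is an example.

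\begin{proposition}\label{local}
Let $f$ be a holomorphic family over $U$ with a horseshoe on $U$, and let $a(s)=s$. Let $g$ be another holomorphic family over $U$, with a holomorphic marked point $b$. Assume that
\[ T_{g,b}=\lambda\,T_{f,a}\qquad\text{for some }\lambda>0. \]
Let $\omega\in\Omega$, and let $t$ be the fixed point of $h_\omega$.
\begin{enumerate}
\item There is a holomorphic map $\sigma:U\to\bP^1$ such that $\sigma^*\mu_{g_t}$ is a positive multiple of $\mu_{f_t}|_U$.
\item If $f_t$ is non-exceptional, then so is $g_t$, and $(a(t),b(t))$ lies on an irreducible curve that dominates both factors and is preperiodic for some $(f_t^\alpha,g_t^\beta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e=\deg g$. For large $m$, let $k_m\geq0$ be the integer for which
\[ \kappa_m:=\lambda\,e^{k_m}d^{-m}\in[1,e). \]
The increments $l_m=k_{m+1}-k_m$ are nonnegative and bounded. Define $\sigma_m:U\to\bP^1$ by
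\[ \sigma_m(w)=g_s^{k_m}(b(s)),\qquad s=\phi_m(w). \]
By the hypothesis,
\[ (\phi_m,\sigma_m)^*\hat T_g=e^{k_m}\phi_m^*T_{g,b}=\kappa_m\,d^m\phi_m^*T_{f,a}. \]
Apply \eqref{similarity} and Lemma \ref{normality} along subsequences on which $\kappa_m$ converges. We find that $\{\sigma_m\}$ is normal, and that its limits belong to
\[ \cS=\{\sigma:U\to\bP^1\text{ holomorphic}:\sigma^*\mu_{g_t}=\kappa\,\mu_{f_t}|_U\text{ for some }\kappa\in[1,e]\}. \]
This proves (1). The members of $\cS$ are nonconstant. From now on, assume that $f_t$ is non-exceptional.

\smallskip
{\em Step 1: the set $\cS$ is finite.} By Lemma \ref{normality} with constant maps $\phi_m$, the set $\cS$ is compact for locally uniform convergence. If it were infinite, there would be distinct $\sigma^{(k)}\in\cS$ converging to some $\sigma\in\cS$. Choose a point of $U$ in the Julia set of $f_t$ that is not critical for $\sigma$. On a small disk about it, the maps $\sigma^{-1}\circ\sigma^{(k)}$ contradict Theorem \ref{rigidity}(1).

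\smallskip
{\em Step 2: the limits satisfy an exact recursion.} Choose $\hat\sigma_m\in\cS$ whose distance to $\sigma_m$ tends to $0$, in a metric for locally uniform convergence. By \eqref{recursion},
\[ \sigma_{m+1}(w)=g_s^{l_m}\big(\sigma_m(\gamma_{\omega_m}(s,w))\big),\qquad s=\phi_{m+1}(w). \]
Here $s\to t$ uniformly, and $\gamma_{\omega_m}$ takes values in a compact subset of $U$. So the distance between the two sides of
\begin{equation}\label{exact}
\hat\sigma_{m+1}=g_t^{l_m}\circ\hat\sigma_m\circ\gamma_{\omega_m}(t,\cdot)
\end{equation}
tends to $0$. Both sides range over a finite set of maps. Therefore \eqref{exact} holds for all large $m$.

\smallskip
{\em Step 3: the points $z_m$ stay away from the critical points of $\hat\sigma_m$.} Otherwise, along a subsequence, $\hat\sigma_m=\sigma$ is fixed, $\tau^m\omega\to\omega^*\in\Omega$, and $h_{\omega^*}(t)$ is critical for $\sigma$. Fix $j\geq1$. For large $m$ in the subsequence, iterating \eqref{exact} gives
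\[ \hat\sigma_{m+j}=g_t^{k_{m+j}-k_m}\circ\sigma\circ\Gamma_{\omega^*,j}(t,\cdot). \]
So $h_{\tau^j\omega^*}(t)$ is critical for a member of $\cS$. These points are distinct as $j$ varies, because $\Omega$ has no periodic points. They lie in a compact subset of $U$, where the finitely many maps in $\cS$ have only finitely many critical points. This is a contradiction.

It follows that there is $\delta>0$ such that, for all large $m$, the map $\hat\sigma_m$ is injective on $D(z_m,\delta)\subset U$. Its image contains a spherical disk of fixed radius about $\hat\sigma_m(z_m)$.

\smallskip
{\em Step 4: the orbit lies on the graph.} Put $w_m=g_t^{k_m}(b(t))=\sigma_m(z_m)$. The distance from $w_m$ to $\hat\sigma_m(z_m)$ tends to $0$. So for large $m$ there is a unique $y_m\in D(z_m,\delta)$ with $\hat\sigma_m(y_m)=w_m$, and $|y_m-z_m|\to0$.

The points $z_{m+1}$ lie in a compact subset of $U$, so $\gamma_{\omega_m}(t,U)$ contains a disk of fixed radius about $z_m$. Hence, for large $m$, we have $y_m=\gamma_{\omega_m}(t,f_t(y_m))$ and $f_t(y_m)\in D(z_{m+1},\delta)$. By \eqref{exact},
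\[ \hat\sigma_{m+1}(f_t(y_m))=g_t^{l_m}(w_m)=w_{m+1}. \]
Uniqueness gives $y_{m+1}=f_t(y_m)$. Consequently,
\[ |y_m-z_m|\leq\tfrac14|y_{m+1}-z_{m+1}| \]
for all large $m$. Since these distances are bounded, $y_m=z_m$ for large $m$.

We have shown that $(f_t^m(a(t)),g_t^{k_m}(b(t)))$ lies on the graph of $\hat\sigma_m$. Apply Theorem \ref{rigidity}(2) on $D(z_m,\delta)$, and pull the resulting curve back by $(f_t^m,g_t^{k_m})$ as in \S\ref{elementary}. This proves (2).
\end{proof}

\bigskip
\section{Small points in the non-degenerate case}

In this section, we combine Propositions \ref{restriction} and \ref{local} to prove the following statement, from which the main theorems will be deduced.

\begin{theorem}\label{core}
Let $V$ have dimension $n$, and let $E$ be a set of $n+1$ pairs over $V$, all defined over $\Qbar$. Assume that $E$ contains an active set of size $n$ and that $E$ has small points. Then any circuit $I\subset E$ satisfies an elementary relation.
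\end{theorem}

\subsection{A chart with horseshoes}

\begin{lemma}\label{horseshoe chart}
Suppose that $\{1,\ldots,n\}$ is active. After replacing each $(f_i,a_i)$ by a pair of the form $(f_i^{p_i},\xi_{i,m})$, there are a polydisk $\bU=\prod U_i$ and an open embedding $\theta:\bU\to V(\C)$ such that, for each $i$, we have $a_i(\theta(z))=z_i$ and the family $f_{i,\theta(z)}$ has a horseshoe on $U_i$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{charts}, fix $i$, and put $f=f_{i,t_0}$. In the $i$-th disk, choose a repelling point $q$, of period $p$, outside the forward orbits of the critical points. Let $\alpha$ be the branch of $f^{-p}$ that fixes $q$; it contracts a disk $D$ about $q$. Some $q'\in D\setminus\{q\}$ satisfies $f^{pj}(q')=q$, and there is a branch $\beta$ of $f^{-pj}$ near $q$ with $\beta(q)=q'$.

Choose a disk $U_i$ about $q$, relatively compact in $D$ and in the original disk, so small that $\beta$ is defined near $\overline{U_i}$ and $\beta(\overline{U_i})\subset D\setminus\overline{U_i}$. For large $l$, the maps $\alpha^{l+j}$ and $\alpha^l\circ\beta$ are inverse branches of the same iterate $f^{p_i}$. They map $\overline{U_i}$ to disjoint subsets of $U_i$, with derivatives smaller than $1/5$.

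These branches continue holomorphically to parameters near $t_0$. By the Cauchy estimates, the derivatives of $\theta_k$ tend to $0$ on $\overline{\bU}$. So $\theta=\theta_k$ and $m=m_k$ have the required properties for large $k$. The map $\theta$ is an open embedding because it has a left inverse and $\dim V=n$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}
If $I=\{i\}$, then $T_i=0$. By Theorem \ref{stable}, either $a_i$ is preperiodic or the pair is isotrivial. In the second case its canonical height is constant, hence zero. So (R1) holds.

Assume from now on that $|I|\geq2$. For each $j\in I$, the set $E\setminus\{j\}$ is active. Indeed, a maximal active subset of $E$ containing $I\setminus\{j\}$ has $n$ elements by Corollary \ref{matroid}, and it cannot contain $j$.

\smallskip
{\em Step 1: from small points to preperiodic points.} By Theorem \ref{YZ}(2), we have $(\sum_{i\in E}\Lbar_i)^{n+1}=0$. All terms in the expansion are nonnegative, so the intersection number $\Lbar_E$ vanishes. By Corollary \ref{flags}(3), for each $j\in I$,
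\begin{equation}\label{transfer}
t\text{ transversally prerepelling for }E\setminus\{j\}\quad\Longrightarrow\quad t\in\Preper(E).
\end{equation}
In particular, $\Preper(E)$ is Zariski dense, by Theorem \ref{density}.

\smallskip
{\em Step 2: exceptional maps of one type.} Suppose that the maps $f_i$, $i\in I$, are all exceptional and of the same type. No $a_i$ with $i\in I$ is preperiodic, since $|I|\geq2$. After a base change, the lifts $P_i$ form a section $P$ of $\prod_{i\in I}G_i$. It takes torsion values on a Zariski-dense set.

In the multiplicative case, $P:V\to\Gm^I$ is not dominant, because $T_I=0$. By Laurent's theorem \cite{Laurent}, an irreducible subvariety of a torus with dense torsion is a torsion coset. So $P$ lies in a proper algebraic subgroup.

In the elliptic case, $T_i$ is a positive multiple of the pullback of the Betti form by $P_i$. So $T_I=0$ means that the Betti map of $P$ has real rank less than $2|I|$. By the theorem of Gao and Habegger \cite[Theorem 1.3]{GH}, a subvariety of an abelian scheme of relative dimension $g$ has Betti rank $2g$ if its torsion points are Zariski dense in it and its multiples are Zariski dense in the scheme. So again $P$ lies in a proper algebraic subgroup of the generic fiber.

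In either case, this subgroup lies in the kernel of a nonzero homomorphism to a one-dimensional group, and (R3) holds.

\smallskip
In the remaining cases, we can write $E=\{0,1,\ldots,n\}$ with $0,1\in I$, so that
\begin{enumerate}
\item[(a)] $f_1$ is non-exceptional, or
\item[(b)] $f_1$ has elliptic type and $f_0$ has multiplicative type.
\end{enumerate}
Apply Theorem \ref{YZ}(1) to $E\setminus\{1\}$. After shrinking $V$, we may assume that
\begin{equation}\label{no curves}
T_0+T_2+\cdots+T_n\neq0\quad\text{on every curve in $V$ defined over }\Qbar.
\end{equation}

\smallskip
{\em Step 3: a Cantor family of disks.} Apply Lemma \ref{horseshoe chart} to $\{1,\ldots,n\}$, and identify $\bU$ with its image. The replacement of the pairs multiplies their currents by positive constants. It does not affect \eqref{transfer} or \eqref{no curves}, and (R2) for the new pairs implies (R2) for the old ones. Let $h_{i,\omega}:\bU\to U_i$ be the functions of \S\ref{horseshoes} for the $i$-th horseshoe.

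For $\bom=(\omega^1,\ldots,\omega^n)\in\Sigma^n$, the map $z\mapsto(h_{i,\omega^i}(z))_i$ is a $\frac13$-contraction of $\bU$ into a compact subset. So the $n$ hypersurfaces
\begin{equation}\label{leaves}
z_i=h_{i,\omega^i}(z),\qquad 1\leq i\leq n,
\end{equation}
meet transversally at a single point $z(\bom)$. The map $\bom\mapsto z(\bom)$ is continuous and injective. If $\bom$ is periodic, then $z(\bom)$ is an algebraic point, transversally prerepelling for $\{1,\ldots,n\}$.

For $\eta=(\omega^2,\ldots,\omega^n)\in\Sigma^{n-1}$, the equations \eqref{leaves} with $i\geq2$ define a graph over $U_1$. Its parameterization $\delta_\eta:U_1\to\bU$ is holomorphic and $1$-Lipschitz, and it depends continuously on $\eta$. Pulling back by $\delta_\eta$, we obtain a horseshoe for $f_1$ over $U_1$, with marked point $a_1(\delta_\eta(s))=s$. The measures $\delta_\eta^*T_0$ and $\delta_\eta^*T_1$ depend continuously on $\eta$, and $\delta_\eta^*T_1\neq0$ by \eqref{similarity}.

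\smallskip
{\em Step 4: proportionality on the disks.} Let $\eta$ be periodic. Then $\delta_\eta(U_1)$ is an open piece of an irreducible curve $C$, defined over $\Qbar$, on which $a_2,\ldots,a_n$ are preperiodic. We have $T_1\neq0$ on $C$, and also $T_0\neq0$ on $C$ by \eqref{no curves}. By \eqref{transfer}, both $a_0$ and $a_1$ are preperiodic at the infinitely many points $z(\omega,\eta)\in C$ with $\omega$ periodic. Theorem \ref{YZ}(3), applied to each of the two pairs on $C$, gives
\begin{equation}\label{proportional}
\delta_\eta^*T_0=\lambda(\eta)\,\delta_\eta^*T_1
\end{equation}
with $\lambda(\eta)>0$.

Periodic points are dense in $\Sigma^{n-1}$. Near any $\eta$, we can integrate both measures against a test function whose integral against $\delta_\eta^*T_1$ is positive. This shows that $\lambda$ extends continuously to $\Sigma^{n-1}$ and that \eqref{proportional} holds for all $\eta$. Choose a product $O\subset\Sigma^{n-1}$ of cylinder sets on which $\lambda>0$. (If $n=1$, then $O$ is a single point and $C=V$.)

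\smallskip
{\em Step 5: a generic parameter.} We claim that the compact set $\cK=z(\Omega\times O)$ contains a point that lies on no proper subvariety of $V$ defined over $\Qbar$. If not, Baire's theorem gives a proper Zariski-closed set $Y$ that contains a nonempty relatively open subset of $\cK$. Choose $Y$ of least dimension. Then this open subset contains a smooth point $z(\bom)$ of $Y$. None of the $n$ factors of $\Omega\times O$ has isolated points. Varying only $\omega^j$, we see that $T_{z(\bom)}Y$ contains the tangent line of the curve defined by the equations \eqref{leaves} with $i\neq j$. These $n$ lines are independent by transversality. This contradicts $\dim Y<n$ and proves the claim.

Let $t=z(\omega,\eta)$ be such a point. Evaluation at $t$ embeds $\Qbar(V)$ in $\C$, and it takes the generic pair $(f_i,a_i)$ to $(f_{i,t},a_i(t))$. The type of a map and the validity of (R2) are unchanged by an extension of algebraically closed fields. Apply Proposition \ref{local} on the disk $\delta_\eta$, with $(f,a)=(f_1,a_1)$ and $(g,b)=(f_0,a_0)$.

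In case (b), the measure $\mu_{f_{1,t}}$ has full support. So part (1) of that proposition gives a nonconstant holomorphic map from $U_1$ into the Julia set of $f_{0,t}$. This is impossible, as that set is a circle or an arc. In case (a), part (2) gives (R2) at $t$, and hence for the generic pairs.
\qed

\bigskip
\section{Proof of the main theorems}

In this section, we remove the non-degeneracy assumption from Theorem \ref{core}. We do this first for preperiodic points. That case gives Theorem \ref{main2}, which in turn gives the case of small points.

\subsection{Preperiodic points}

\begin{proposition}\label{MM}
Over $\C$, if $I$ is not active and $\Preper(I)$ is Zariski dense, then $I$ satisfies an elementary relation.
\end{proposition}

\begin{proof}
We may replace $I$ by a circuit that it contains. Put $\nu=|I|-1$. By Corollary \ref{excess}, there are irreducible subvarieties $Z$ of codimension at most $\nu$, with Zariski-dense union, on which all $a_i$, $i\in I$, are preperiodic.

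Suppose first that the pairs are defined over $\Qbar$. Choose $j\in I$, and complete the active set $I\setminus\{j\}$ by $b:V\to\bA^{n-\nu}$. Let $E$ consist of $I$ and these $n-\nu$ auxiliary pairs. If $Z$ meets the open set of Lemma \ref{dimension bound}, then $b|_Z$ is generically finite onto its image. It is therefore dominant, since $\dim Z\geq n-\nu$. So the points where all coordinates of $b$ are $\Lambda$-preperiodic are dense in $Z$. Hence $\Preper(E)$ is Zariski dense in $V$, and Theorem \ref{core} applies.

In general, choose a finitely generated $\Qbar$-algebra $R\subset\C$ and an integral model $V'$ of $V$, flat over $R$, over which the pairs are defined. View $V'$ as a variety over $\Qbar$. The morphism of schemes $V\to V'$ is flat and dominant. So the closure $Z'$ of the image of each $Z$ has codimension at most $\nu$ in $V'$, and the $Z'$ have dense union. All $a_i$, $i\in I$, are preperiodic on each $Z'$. By Lemma \ref{dimension bound}, the set $I$ is not active over $V'$. The first case now gives an elementary relation over $V'$, and it pulls back to $V$.
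\end{proof}

\subsection{Proof of Theorem \ref{main2}}
After a generically finite base change and conjugation, we may assume that $0,1,\infty$ are persistently periodic for every $f_i$. Only finitely many M\"obius transformations conjugate a given map to one for which these three points have prescribed periods. So we may regard $\rho_J$ as the map
\[ \rho_J:V\rightarrow\prod_{i\in J}(\Rat_{d_i}\times\bP^1),\qquad t\mapsto(f_{i,t},a_i(t))_{i\in J}, \]
without changing the dimension of its image. The $j$-th pair is isotrivial on an irreducible subvariety exactly when $\rho_j$ is constant there. The current $T_J$ is pulled back from $\rho_J(V)$, so
\begin{equation}\label{Hall}
J\text{ active}\quad\Longrightarrow\quad\dim\rho_J(V)\geq|J|.
\end{equation}

\begin{proposition}\label{circuit}
If a circuit $I$ satisfies no elementary relation, then $\dim\rho_I(V)=|I|-1$.
\end{proposition}

\begin{proof}
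Put $\nu=|I|-1$. By \eqref{Hall}, we have $\dim\rho_I(V)\geq\nu$. After shrinking $V$, each $\rho_j$ is given in affine coordinates by a finite set $B_j$ of regular functions, which we view as auxiliary pairs.

Let $j\in I$ and $b\in B_j$. We claim that $(I\setminus\{j\})\cup\{b\}$ is not active. Otherwise, let $t$ be transversally prerepelling for this set. The equations for $I\setminus\{j\}$ define the last member $Z\ni t$ of a flag, and $b$ is nonconstant on $Z$ by transversality. So the $j$-th pair is not isotrivial on $Z$. But $T_j=0$ on $Z$, by Corollary \ref{flags}(2). By Theorem \ref{stable}, the point $a_j$ is preperiodic on $Z$. Thus $t\in\Preper(I)$. Such parameters $t$ are Zariski dense, and Proposition \ref{MM} gives an elementary relation. This contradiction proves the claim.

The claim says that $I\setminus\{j\}$ is a maximal active subset of $I\cup\{b\}$. By Corollary \ref{matroid}, every active subset of $I\cup\{b\}$ has at most $\nu$ elements. This holds for every $b$ in $B=\bigcup_{j\in I}B_j$. So any $\nu$ elements of $I$ form a maximal active subset of $I\cup B$. By Corollary \ref{matroid} again, active subsets of $B$ have at most $\nu$ elements. Algebraically independent functions are active, so $\dim\rho_I(V)\leq\nu$.
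\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The conditions are necessary by Proposition \ref{easy}(1) and \eqref{Hall}. Conversely, if the wedge product vanishes, there is a circuit $I$. Either $I$ satisfies an elementary relation, and the pairs are related by Lemma \ref{Psi}, or $\dim\rho_I(V)<|I|$ by Proposition \ref{circuit}.
\end{proof}

\subsection{Small points}

\begin{proposition}\label{Bogomolov}
Over $\Qbar$, if $I$ is not active and has small points, then $I$ satisfies an elementary relation.
\end{proposition}

\begin{proof}
We may assume that $I$ is a circuit. Suppose that it satisfies no elementary relation. By Proposition \ref{circuit}, the closure $V'$ of $\rho_I(V)$ has dimension $|I|-1$. Our pairs are pulled back from the tautological pairs over $V'$. These again form a circuit and have small points. Theorem \ref{core}, applied over $V'$ with $E=I$, gives an elementary relation, a contradiction.
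\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main3}}

\begin{lemma}\label{orbit closure}
Let $\Psi$ be a split endomorphism of $(\bP^1)^N$ with nonconstant factors, and let $a$ be a point. Suppose that, for every $J$ with $|J|=\nu+1$, the point $a_J$ lies in a proper $\Psi_J$-preperiodic subvariety. Then $a$ lies in a $\Psi$-preperiodic subvariety of dimension at most $\nu$.
\end{lemma}

\begin{proof}
Let $W_k$ be the Zariski closure of $\{\Psi^j(a):j\geq k\}$. By hypothesis, $W_0$ dominates no product of $\nu+1$ factors, so $\dim W_0\leq\nu$. For large $k$ we have $W_k=W_{k+1}=\Psi(W_k)$, so $\Psi$ permutes the components of $W_k$. Let $Y'$ be a component containing $\Psi^k(a)$, and let $Y$ be a component of $\Psi^{-k}(Y')$ containing $a$. Since $\Psi$ is finite and flat, $\Psi^k(Y)=Y'$. So $Y$ is preperiodic and $\dim Y\leq\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
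Let $V$ be a smooth affine open subset of $\cX$, and let $a=(a_1,\ldots,a_N)$ be given by the coordinates. By \eqref{invariance}, we have $\hat T_\Phi^{\wedge k}\wedge[\cX]\neq0$ exactly when there is an active set of size $k$. A special subvariety over $\overline{\C(V)}$ has a dense set of preperiodic points, so it is defined over $\overline{\C(S)}$. It contains $a$ exactly when it contains $X$. Thus $r_{\Phi,\cX}$ is the least dimension of a special subvariety through $a$.

Now (2) implies (1) by Proposition \ref{easy}(2), and (1) implies (3) over $\Qbar$. Assume (1) or (3), and let $\nu$ be the largest size of an active subset of $\{1,\ldots,N\}$. By Proposition \ref{MM} or Proposition \ref{Bogomolov}, every set of $\nu+1$ indices satisfies an elementary relation. By Lemmas \ref{Psi} and \ref{orbit closure}, the point $a$ lies in a subvariety of dimension at most $\nu$ that is preperiodic for the map $\Psi$ of \S\ref{elementary}. Hence $r_{\Phi,\cX}\leq\nu$, which is (2). The last assertion follows from $\nu\leq\dim\cX=\dim X+\dim S$.
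\end{proof}

Corollary \ref{marked points} is the case where $S=V$ and $\cX$ is the graph of $(a_1,\ldots,a_N)$.

\begin{proof}[Proof of Theorem \ref{main3}]
The arithmetic volume of a nef adelic line bundle is its top self-intersection number \cite[Theorem 5.2.2]{YZ}. If it is positive, the geometric part is big \cite[Theorems 5.3.7 and 5.3.8]{YZ}, so $\cX$ is non-degenerate. Assume then that $\cX$ is non-degenerate. By Theorem \ref{YZ}(2), the volume vanishes exactly when condition (3) of Theorem \ref{main1} holds. For non-degenerate $\cX$, condition (2) of that theorem says that $r_{\Phi,\cX}\leq\dim\cX$.
\end{proof}

\bigskip
\section{Fiber powers and postcritically finite maps}

In this section, we prove the two remaining theorems of the Introduction.

\subsection{The optimal fiber power}

\begin{proof}[Proof of Theorem \ref{fiber power}]
Condition (1) implies (2) for every $m$, because special fibers have dense sets of preperiodic points. The assertion about small points is Theorem \ref{main1} for $\cX^{(m)}$.

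Assume (2), and put $\ell=\dim S$. We first show that $mc\leq\ell$. Let $J$ be free, with $|J|=\dim X+c$. The coordinates indexed by $J$ in the $m$ copies give $m(\dim X+c)$ pairs over $\cX^{(m)}$, which has dimension $\ell+m\dim X$. If $mc>\ell$, these pairs do not form an active set. By Proposition \ref{MM}, they satisfy an elementary relation. We rule out each type, working over $K=\overline{\C(S)}$, over which the relation is defined.

Type (R1) is impossible because $X$ dominates each factor. A relation (R2) within one copy contradicts the freeness of $J$. One between different copies is impossible, because the two coordinates are algebraically independent over $K$. A relation (R3) has the form $Q_1+\cdots+Q_m=0$, where $Q_k$ collects the terms from the $k$-th copy. Then $Q_k$ is algebraic both over the function field of the $k$-th copy of $X$ and over that of the product of the other copies. So $Q_k$ is a $K$-point. For a copy that occurs in the relation, this places a projection of $X$ in the image of a proper coset, again contradicting freeness.

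Thus $mc\leq\ell$. Since $m\geq m_0$, this forces $c=0$.

We finish as in \cite[\S9]{DM}. If $\dim X=N$ there is nothing to prove. Otherwise, let $J$ have $\dim X+1$ elements, and suppose that $X$ projects onto a hypersurface in $(\bP^1)^J$. Write it as $H_J\times(\bP^1)^{J\setminus E_J}$, where the equation of $H_J$ involves every coordinate in $E_J$. The $H_J$ are the essential hypersurface shadows of \cite{DM}. For $J'\subset J$, the projection of $X$ to $(\bP^1)^{J'}$ is surjective unless $J'\supset E_J$, in which case its image is $H_J\times(\bP^1)^{J'\setminus E_J}$. As $c=0$, the set $J$ is not free. Hence $H_J$ is weakly special.

By (2), the preperiodic points are dense in $\cX$. So for a Zariski-dense set of $s$, the fiber $X_s$ contains a preperiodic point whose exceptional coordinates all lift to their groups. A coset containing a torsion point is a torsion coset. Therefore all shadows are special at these parameters. A subvariety whose essential shadows are all special is special \cite[Proposition 8.1]{DM}, and (1) follows.
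\end{proof}

\begin{remark}\label{sharp}
The bound $m_0$ cannot be lowered. Let $\ell\geq c\geq1$ and $k=\lfloor\ell/c\rfloor$. Let $\Phi$ be a constant family on $(\bP^1)^{c+1}$ with non-exceptional factors. Over $S=\bA^{kc}\times\bA^{\ell-kc}$, let $X_s$ be the graph of
\[ z\mapsto\big(z^k+p_1(z),\ldots,z^k+p_c(z)\big), \]
where the first factor of $S$ parameterizes the polynomials $p_j$ of degree less than $k$. By interpolation, $\cX^{(k)}$ dominates $((\bP^1)^{c+1})^k$. So the preperiodic points are dense in $\cX^{(k)}$, and $k=m_0-1$. The $c+1$ coordinates form an active set over $\cX$, so $X$ lies in no proper special subvariety, by Proposition \ref{easy}(1). Its defect is therefore $c$, and the special fibers are not dense.
\end{remark}

\subsection{The dynamical Andr\'e--Oort conjecture}

\begin{proof}[Proof of Theorem \ref{DAO}]
If the generic map is exceptional, all critical points are preperiodic and every assertion holds. So assume it is not. Then (R3) does not occur for the pairs $(f,c_i)$, and in (R2) we have $\alpha=\beta$. Thus every elementary relation is preperiodic for $(f,\ldots,f)$.

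Assume (1), or assume that there are small points. No set of $n+1$ indices is active, so (2) follows from Proposition \ref{MM} or Proposition \ref{Bogomolov}. Let $B$ be a maximal active set. For $j\notin B$, the set $B\cup\{j\}$ satisfies an elementary relation. By Proposition \ref{easy}(1), this relation must involve $j$. This gives the final assertion of the theorem.

Now assume (2), and again let $B$ be a maximal active set. It is known that $|B|=n$ (see \cite[\S1.4]{DM}), and this also follows quickly from our results. Indeed, by Corollary \ref{flags}(2), all critical points have vanishing current on the last members of the flags for $B$. These subvarieties have dimension $n-|B|$ and Zariski-dense union. By McMullen's theorem \cite[Theorem 2.2]{McMullen}, a stable algebraic family is isotrivial or flexible Latt\`es. Since $V\to\mathrm M_d$ is generically finite onto its image and the generic map is not Latt\`es, we must have $|B|=n$.

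By Lemma \ref{orbit closure}, the point $(c_1,\ldots,c_{2d-2})$ lies in a special subvariety of dimension at most $n$. So its graph satisfies condition (2) of Theorem \ref{main1}. This gives (1), and over $\Qbar$ it gives small points.
\end{proof}

\bigskip

\begin{thebibliography}{GNY2}

\bibitem[Ba1]{Baker1} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. 13 (2006).

\bibitem[Ba2]{Baker2} M.~Baker, \emph{A finiteness theorem for canonical heights attached to rational maps over function fields}, J. Reine Angew. Math. 626 (2009).

\bibitem[BD1]{BD1} M.~Baker and L.~DeMarco, \emph{Preperiodic points and unlikely intersections}, Duke Math. J. 159 (2011).

\bibitem[BD2]{BD2} M.~Baker and L.~DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi 1 (2013).

\bibitem[BE]{BE} X.~Buff and A.~Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex Dynamics: Families and Friends, A K Peters, 2009.

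\bibitem[De]{D} L.~DeMarco, \emph{Bifurcations, intersections, and heights}, Algebra Number Theory 10 (2016).

\bibitem[DM1]{DM:conj} L.~DeMarco and N.~M.~Mavraki, \emph{The geometry of preperiodic points in families of maps on $\bP^N$}, arXiv:2407.10894.

\bibitem[DM2]{DM} L.~DeMarco and N.~M.~Mavraki, \emph{Dynamical relations on $\bP^1$, higher bifurcations, and arithmetic bigness}, arXiv:2610.40147.

\bibitem[Du]{Dujardin} R.~Dujardin, \emph{The supports of higher bifurcation currents}, Ann. Fac. Sci. Toulouse Math. 22 (2013).

\bibitem[DFG]{DFG} R.~Dujardin, C.~Favre, and T.~Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, arXiv:2201.04116.

\bibitem[FG]{FG} C.~Favre and T.~Gauthier, \emph{The Arithmetic of Polynomial Dynamical Pairs}, Ann. of Math. Stud. 214, Princeton University Press, 2022.

\bibitem[Ga]{Gao} Z.~Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. 156 (2020).

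\bibitem[GH]{GH} Z.~Gao and P.~Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.

\bibitem[GNY1]{GNY1} D.~Ghioca, K.~D.~Nguyen, and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps}, J. Eur. Math. Soc. 21 (2019).

\bibitem[GNY2]{GNY2} D.~Ghioca, K.~D.~Nguyen, and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for endomorphisms of $(\bP^1)^n$}, Compos. Math. 154 (2018).

\bibitem[GY]{GY} C.~Gong and J.~W.~Yap, \emph{Non-archimedean rigidity and uniformity for common preperiodic points}, arXiv:2607.19252.

\bibitem[Gu]{Guo} R.~Guo, \emph{An integration formula of Chern forms on quasi-projective varieties}, preprint.

\bibitem[JX1]{JX:local} Z.~Ji and J.~Xie, \emph{Local rigidity of Julia sets}, arXiv:2302.02562.

\bibitem[JX2]{JX:DAO} Z.~Ji and J.~Xie, \emph{DAO for curves}, arXiv:2302.02583.

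\bibitem[JY]{JY} Z.~Ji and J.~W.~Yap, \emph{Non-archimedean rigidity and the uniform dynamical Manin--Mumford for $(\bP^1)^n$}, arXiv:2610.40152.

\bibitem[Ku]{Kuhne} L.~K\"uhne, \emph{The relative Bogomolov conjecture for fibered products of elliptic curves}, arXiv:2103.06203.

\bibitem[La]{Laurent} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

\bibitem[Le]{Levin} G.~Levin, \emph{Symmetries on Julia sets}, Math. Notes 48 (1990).

\bibitem[LP]{LP} G.~Levin and F.~Przytycki, \emph{When do two rational functions have the same Julia set?}, Proc. Amer. Math. Soc. 125 (1997).

\bibitem[MS]{MS} N.~M.~Mavraki and H.~Schmidt, \emph{On the dynamical Bogomolov conjecture for families of split rational maps}, arXiv:2201.10455.

\bibitem[MSW]{MSW} N.~M.~Mavraki, H.~Schmidt, and R.~Wilms, \emph{Height coincidences in products of the projective line}, Math. Z. 304 (2023).

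\bibitem[Mc]{McMullen} C.~McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).

\bibitem[Mi]{Milnor} J.~Milnor, \emph{On Latt\`es maps}, in Dynamics on the Riemann Sphere, European Mathematical Society, 2006.

\bibitem[ND]{ND} K.-H.~Nguyen-Dang, \emph{Torsion, Betti rank, and small points in semiabelian schemes}, arXiv:2609.14927.

\bibitem[Ta]{Tan} Tan Lei, \emph{Similarity between the Mandelbrot set and Julia sets}, Comm. Math. Phys. 134 (1990).

\bibitem[YZ]{YZ} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Za]{Zalcman} L.~Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly 82 (1975).

\end{thebibliography}

\end{document}
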